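\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Nb}{\mathcal N}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the distortion of knots in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 2$, we show that there are knotted $n$-spheres in $\R^{n+2}$ all of whose representatives have large homological distortion, already in degrees at most $n-2$. No bound on volume is assumed. Hence in no dimension can all knots be realized by uniformly linearly locally contractible, or uniformly quasisymmetric, spheres. For $n=2$ the lower bound applies to Gromov's distortion itself.
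\end{abstract}

\section{Introduction}

Fix $n\geq 2$. An \emph{$n$-knot} is the image $K$ of a smoothly embedded $n$-sphere under a homeomorphism of $\R^{n+2}$. Two $n$-knots are \emph{equivalent} if such a homeomorphism takes one to the other. Gromov's \emph{distortion} $\delta(K)$ is the supremum, over pairs of points of $K$, of the ratio of intrinsic to Euclidean distance.

Bounded distortion says that nearby points of $K$ are joined inside a ball of comparable size. On a sphere of higher dimension one asks the same of cycles. The \emph{homological distortion} $\delta_k(K)$ is the infimum of all $D\geq 1$ for which the maps
\begin{equation}\label{def}
\widetilde H_j(K\cap B(x,r);\mathbb Z)\longrightarrow\widetilde H_j(K\cap B(x,Dr);\mathbb Z)
\end{equation}
vanish for all $x\in K$, $r>0$ and $0\leq j\leq k$. Thus $\delta_0\leq\delta_1\leq\cdots\leq\delta_{n-1}$ and $\delta_0\leq\delta$.

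Gromov \cite[p.~114]{gromov} asked whether all knotted curves in $\R^3$ can be realized with uniformly bounded distortion, and Pardon \cite{pardon} proved that they cannot. We consider the corresponding problem for spheres.

\begin{question}
Is there a constant $D(n)$ such that every $n$-knot is equivalent to one with $\delta_{n-1}\leq D(n)$?
\end{question}

The answer is no in every dimension, and the top degree is not needed. For odd $q\geq 3$, let $K_{n,q}$ be the $n$-knot obtained by applying Artin's spinning construction $n-1$ times to the $(2,q)$-torus knot.

\begin{theorem}\label{main}
There is $a=a(n)>0$ such that every $n$-knot $K$ equivalent to $K_{n,q}$ satisfies $\delta_{n-2}(K)\geq\frac12(\log\log q)^{a}$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $n\geq 2$ and $D\geq 1$. If $q$ is large, no representative of $K_{n,q}$ is linearly locally contractible with constant $D$, or is the image of the round sphere under a weakly $D$-quasisymmetric embedding. If $n=2$, no representative has $\delta\leq D$.
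\end{corollary}

Theorem \ref{main} follows from two general estimates. Both involve the \emph{winding} of $K$,
\begin{equation}
w(K,L)=\sup\bigl\{\,|\lk(\gamma,K)|\bigm|\operatorname{length}(\gamma)\leq L\cdot\dist(\gamma,K)\bigr\},
\end{equation}
where $\gamma$ ranges over closed rectifiable curves disjoint from $K$. Throughout, $C$ denotes constants depending only on $n$.

\begin{theorem}\label{windthm}
For every $n$-knot $K$ and every $L\geq 1$,
\begin{equation}
w(K,L)\leq\exp\exp\bigl((2L\,\delta_{n-2}(K))^{C}\bigr).
\end{equation}
\end{theorem}

\begin{theorem}\label{rotthm}
Suppose that $\pi_1(\R^{n+2}\setminus K)$ has a nonabelian representation in $\operatorname{Isom}^+(\mathbb C)$ which sends a meridian to a rotation through an angle $\theta\in(0,\pi]$. Put $\nu=(n+4)^2$. If $\delta_0=\delta_0(K)$ is finite, then
\begin{equation}
\theta\cdot w(K,C\delta_0^{\nu})\geq\frac1{C\delta_0^{\nu}}.
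\end{equation}
\end{theorem}

For $n\geq 3$ we do \emph{not} decide whether $\delta$ alone is unbounded. Theorem \ref{rotthm} shows only that a representative of $K_{n,q}$ with bounded $\delta$ must have winding of order at least $q$. The possibility we cannot exclude is a bundle of many coherently oriented parallel sheets, joined to one another so densely that the distortion stays bounded. We make no claim that the rate in Theorem \ref{main} is sharp.

The earlier work closest to ours concerns curves. Denne and Sullivan \cite{ds} bounded the distortion of nontrivial knots below by $5\pi/3$. Pardon's bound $\min(p,q)/160$ for torus knots was followed by a proof of unboundedness through branched covers, due to Gromov and Guth \cite{gg}, and by a bound in terms of bridge surfaces, due to Blair, Campisi, Taylor and Tomova \cite{bctt}. For closed surfaces of positive genus, Baader, Studer and Z\"ust \cite{bsz} proved the lower bound $\pi/2$. The arguments of \cite{pardon,gg,bctt} all use that a curve of bounded distortion has controlled length in every ball. For $n\geq 2$ no such control of volume is available. Even quasisymmetric spheres can have Hausdorff dimension greater than $n$, and our representatives need not be rectifiable. Theorem \ref{windthm} is the substitute.

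The method of working at an extremal scale, and cutting the region found there into boundedly many pieces, is Pardon's \cite{pardon}. Representations as in Theorem \ref{rotthm} correspond to zeros of the Alexander polynomial on the unit circle, by work of Burde \cite{burde} and de Rham \cite{derham}. We claim no priority for the principle that a zero near $1$ is geometrically expensive. Lifting cycles cell by cell from a grid into a locally acyclic set is a standard device of quantitative topology; see Semmes \cite{semmes}.

\section{Proofs}

We begin with an outline. To bound a linking number, we approximate $K$ by a union of cubes. The fundamental class may have enormous coefficients there, but linear algebra provides \emph{some} cycle with bounded coefficients and nonzero linking number. If this cycle lifts to $K$, its linking number is an integer multiple of that of $K$, which is therefore bounded.

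The hypothesis on $\delta_{n-2}$ lifts all cells except those of dimension $n$, where thin necks of $K$ get in the way. We confine the necks which matter to a neighborhood of a graph (Sections \ref{graphsec} and \ref{bubblesec}). That neighborhood contributes nothing to linking numbers, so the argument can be run on each piece of its complement (Section \ref{windsec}).

For Theorem \ref{rotthm}, each sheet of $K$ determines a center of rotation. We choose the place and scale at which the centers of nearby sheets differ most, relative to a high power of the scale. The two sheets are joined within $K$, and the resulting loop bounds a disk, which we cut into small squares. Squares near $K$ contribute little by extremality. The others contribute at most a multiple of $\theta w$. This is carried out in Section \ref{rotsec}.

Write $N=n+2$, and write $\Nb_t(X)$ for the open $t$-neighborhood of $X$. Whenever $D>\delta_0(K)$, we have:
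\begin{equation}\label{conn}
\text{if $x,y\in K$ and $|x-y|<r$, a path in $K\cap B(x,Dr)$ joins $x$ to $y$.}
\end{equation}
We also use a packing fact. The ends of a path in a set $X\subseteq B(x,t)$ are joined by a chain of at most $2(2t/\epsilon+1)^N$ points of $X$ with steps shorter than $\epsilon$. Indeed, in a chain with fewest points, nonconsecutive points are at least $\epsilon$ apart.

\subsection{A connected set with a thin neighborhood}\label{graphsec}

\begin{lemma}\label{graphlem}
Let $D\geq 2$ satisfy \eqref{conn}, let $S\subseteq K$ have $E\geq 1$ points, and put $\rho=\bigl(80E(9D^2)^N\bigr)^{-1}$. There are a compact connected set $\Gamma$ with $S\subseteq\Gamma\subseteq K$, a finite graph $G$, and maps
\[
\Nb_{2\rho}(\Gamma)\to G\to\Nb_{1/2}(K)
\]
whose composite moves no point by more than $\frac1{20}$.
\end{lemma}

\begin{proof}
Call two points of $K$ adjacent if their distance is less than $\rho$. Let $f$ be the resulting graph distance from a fixed point of $S$. Choose a shortest edge path from that point to each point of $S$, and let $T$ be the set of vertices of these $E$ paths. Replace each edge by a path in $K$ as in \eqref{conn}, and let $\Gamma$ be the union of $T$ and these paths. Then $\Nb_{2\rho}(\Gamma)\subseteq\Nb_{2D\rho}(T)$.

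Put $M=2(9D^2)^N$. By \eqref{conn} and packing, points of $T$ less than $4D\rho$ apart have graph distance less than $M$. So the open sets
\[
U_i=\Nb_{2D\rho}\bigl(\{v\in T\mid iM\leq f(v)<(i+1)M\}\bigr)
\]
satisfy $U_i\cap U_{i'}=\varnothing$ for $|i-i'|\geq 2$. Since $f$ increases by one at each step of a shortest path, $U_i$ is a union of $E$ open sets of diameter at most $2M\rho$. Its components therefore have diameter at most $2EM\rho=\frac1{20}$.

The components of all the $U_i$ cover $\Nb_{2D\rho}(T)$ with multiplicity at most two. Let $G$ be their nerve, and map to $G$ by a partition of unity. Map $G$ to $\R^N$, linearly on edges, by sending each vertex to a point of the corresponding component.
\end{proof}

\subsection{Filling cycles by bubbles}\label{bubblesec}

\begin{lemma}\label{bubblelem}
Let $D\geq 2$ satisfy \eqref{conn}. Let $\Gamma\subseteq K$ be compact and connected, and suppose that $K\cap\overline B(o,R+1)\subseteq\Nb_{1/(20D)}(\Gamma)$. Let $0<r\leq\frac1{20}$, and let $x\in K\cap B(o,R)$ satisfy $\dist(x,\Gamma)>4Dr$. Call a component of $K\setminus\overline B(x,r)$ a \emph{bubble} if it does not contain $\Gamma$. Then:
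\begin{enumerate}
\item Every bubble lies in $B(x,\frac18)$, and all its points are farther than $r$ from $\Gamma$.
\item Every $(n-1)$-cycle in $K\cap B(x,r)$ bounds a chain in the union of $K\cap\overline B(x,r)$ and the bubbles.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a bubble. Its closure meets $\overline B(x,r)$, since $K$ is connected. If $W$ leaves $B(x,\frac18)$, it contains a point $y$ with $|y-x|=\frac18$. By \eqref{conn}, a path in $K\cap B(y,\frac1{20})$ joins $y$ to $\Gamma$. If instead $y\in W$ is within $r$ of $y'\in\Gamma$, a path in $K\cap B(y',2Dr)$ joins them. In both cases the path misses $\overline B(x,r)$, which is impossible for a bubble. This proves (1).

Let $F$ be the closure of the component containing $\Gamma$. It is compact, connected, and disjoint from $B(x,r)$. Since $K$ is an $n$-sphere and $n\geq 2$, Alexander duality identifies $H_{n-1}(K\setminus F)$ with the reduced \v Cech cohomology of $F$ in degree zero. This vanishes, which proves (2).
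\end{proof}

\subsection{Bounded cycles and the proof of Theorem \ref{windthm}}\label{windsec}

\begin{lemma}\label{cramer}
Let $\mathbf A$ be a matrix with entries $0,\pm1$, having at most $J$ nonzero columns and at most $2n$ nonzero entries in each column.
\begin{enumerate}
\item The kernel of $\mathbf A$ is spanned over $\R$ by integer vectors with entries of absolute value at most $(2n)^{J/2}$.
\item A row vector $\lambda$ which annihilates the kernel equals $\beta\mathbf A$ for some real $\beta$ with $\|\beta\|_\infty\leq(2n)^{J/2}\|\lambda\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Cramer's rule to a maximal nonsingular square submatrix. Its determinant is a nonzero integer, and every minor of $\mathbf A$ is at most $(2n)^{J/2}$ in absolute value by Hadamard's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{windthm}]
We may assume that $D=2\delta_{n-2}(K)$ is finite. Put $\Lambda=LD\geq 2$. After scaling, we are given a closed curve $\gamma$ of length at most $L$ with $\dist(\gamma,K)=1$. Fix $o\in\gamma$, and put $R_0=2NL+3$ and $R=R_0+5$.

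\medskip\noindent\emph{Step 1: the pieces.}
Let $S$ be a maximal $\frac1{20D}$-separated subset of $K\cap\overline B(o,R+1)$. It has at most $\Lambda^C$ points. Let $\Gamma$ and $\rho\geq\Lambda^{-C}$ be given by Lemma \ref{graphlem}. Define
\begin{align*}
Z&=\Gamma\cup\bigl(\R^N\setminus B(o,R)\bigr),\\
\Omega(t)&=\{y\in K\mid\dist(y,Z)>t\},\\
A&=\{y\in K\cap\overline B(o,R_0+3)\mid\dist(y,\Gamma)\geq\rho\}.
\end{align*}
Put $r_j=\rho(100D)^{-j}$. For $j\geq 1$, the components of $\Omega(r_j)$ partition the compact set $A$, and these partitions become coarser as $j$ grows. By \eqref{conn}, points of $A$ less than $\rho/(2D)$ apart lie in the same component of $\Omega(r_1)$. So the first partition has at most $\Lambda^C$ parts, and two consecutive partitions agree for some $j\leq\Lambda^C$.

We thus obtain $r$, with $\exp(-\Lambda^C)\leq r$ and $100Dr<\rho$, such that $\Omega(r)$ and $\Omega(100Dr)$ induce the same partition
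\begin{equation}\label{stable}
A=A_1\sqcup\cdots\sqcup A_m,\qquad m\leq\Lambda^C.
\end{equation}
A class in $H_n(K,K\setminus A)$ is determined by its local degrees at the points of $A$ \cite[Lemma 3.27]{hatcher}. Let $\alpha_i$ be the class with local degree $1$ on $A_i$ and $0$ on the rest of $A$. Then $[K]=\sum_i\alpha_i$.

\medskip\noindent\emph{Step 2: a cocycle for the linking number.}
Divide $\R^N$ into closed cubes of side $s$, where $2\sqrt N\,s\,(2D)^n=r$. The number $J$ of cells of this grid in $B(o,R+1)$ is at most $\exp(\Lambda^C)$. Let $Q$ be the union of the cubes which meet the closure of $\Nb_{1/2}(K)$.

By a homotopy moving points at most $\frac14$, deform $\gamma$ to a closed path $\gamma'$ of $\ell\leq 2NL/s$ edges in the dual grid. Then $\gamma'$ misses $Q$. Reordering its edges by direction shows that $\gamma'$ bounds a dual $2$-chain of $\ell^1$-norm at most $\ell^2$, lying within $\ell s$ of a vertex of $\gamma'$. Intersection with this chain is a cellular $n$-cochain $\lambda$, supported on cells in $B(o,R_0)$. It is a cocycle on $Q$, and $\lambda([K])=\pm\lk(\gamma,K)$.

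Let $Y\subseteq\Nb_{2\rho}(\Gamma)$ be the union of the cubes meeting the closure of $\Nb_\rho(\Gamma)$. We claim that $\lambda(g)=0$ for every cellular $n$-chain $g$ of $Y$ whose boundary misses $\overline B(o,R_0+1)$. Indeed, the straight homotopy to the map of Lemma \ref{graphlem} stays in $Q$ and keeps $\partial g$ outside $\overline B(o,R_0+\frac12)$. So $\lambda(g)$ is computed by a class in $H_n(G,G_0)$, where $G_0$ is the preimage of the complement of that ball. This group is zero, because $G$ is a graph and $n\geq 2$.

By Lemma \ref{cramer}(2), there is a real $(n-1)$-cochain $\beta$, supported on cells of $Y$ which meet $\overline B(o,R_0+1)$, such that $\mu=\lambda-\beta\circ\partial$ vanishes on the $n$-cells of $Y$ and satisfies $\|\mu\|_\infty\leq e^{CJ}$. Let $Q'$ be the union of $Y$ and the cubes of $Q$ not contained in $\overline B(o,R_0+3)$. Then $\mu$ vanishes on $Q'$, so it defines a class in $H^n(Q,Q';\R)$. Since $Q'$ contains $K\setminus A$, we get
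\begin{equation}\label{sum}
\pm\lk(\gamma,K)=\sum_{i=1}^m\mu(\alpha_i).
\end{equation}
Note also that $Q'$ contains $Q\cap\Nb_\rho(Z)$.

\medskip\noindent\emph{Step 3: cycles near one piece.}
Fix $i$, and let $O$ be the component of $\Omega(r)$ containing $A_i$. By \eqref{stable}, $O\cap A=A_i$. Let $X$ be the compact set $\{y\in O\mid\dist(y,Z)\geq 10Dr\}$. Let $P$ be the union of the cubes meeting $X$, and let $P'\subseteq Q'$ be the union of those which also meet $\Nb_{20Dr}(Z)$. Write $\mathcal Z$ for the group of cellular $n$-chains of $P$ with boundary in $P'$.

By excision, $[K]$ determines a class in $H_n(X,X\cap\Nb_{20Dr}(Z))$. Its image in $H_n(K,K\setminus A)$ is $\alpha_i$, and its image in $H_n(P,P')$ is represented by some $g_0\in\mathcal Z$. Hence $\mu(g_0)=\mu(\alpha_i)$. We will show that
\begin{equation}\label{divides}
\mu(g)\in\mathbb Z\cdot\mu(\alpha_i)\qquad\text{for every }g\in\mathcal Z.
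\end{equation}
This suffices. If $\mu(\alpha_i)\neq 0$, then $\mu$ does not vanish on $\mathcal Z$. Lemma \ref{cramer}(1) then gives $g\in\mathcal Z$ with $0<|\mu(g)|\leq e^{CJ}$, and \eqref{divides} gives $|\mu(\alpha_i)|\leq e^{CJ}$. By \eqref{sum}, $|\lk(\gamma,K)|\leq me^{CJ}\leq\exp\exp(\Lambda^C)$.

\medskip\noindent\emph{Step 4: proof of \eqref{divides}.}
For each cell $\sigma$ of $P$, choose $x_\sigma\in X$ in a cube containing $\sigma$. Put $t_d=2\sqrt N\,s\,(2D)^d$, so that $t_n=r$. We construct a chain map $\varphi$, in degrees at most $n$, from cellular chains of $P$ to singular chains of $K$.

Send each vertex $v$ to $x_v$. Suppose that each $(d-1)$-cell $\tau$ has been sent into $B(x_\tau,t_{d-1})$. For a $d$-cell $\sigma$, the reduced cycle $\varphi(\partial\sigma)$ then lies in $K\cap B(x_\sigma,2t_{d-1})$. If $d\leq n-1$, it bounds a chain $\varphi(\sigma)$ in $K\cap B(x_\sigma,t_d)$, since $D>\delta_{n-2}(K)$. If $d=n$, we take the chain given by Lemma \ref{bubblelem}(2) with $x=x_\sigma$. It lies in $B(x_\sigma,\frac18)$.

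For an $n$-cell $\sigma$, the chain $\varphi(\sigma)$ meets $A$ only in $A_i$. Indeed, \eqref{conn} joins each point of $K\cap\overline B(x_\sigma,r)$ to $x_\sigma$ inside $B(x_\sigma,2Dr)$, so $K\cap\overline B(x_\sigma,r)\subseteq O$. A bubble which meets $A$ lies in $\Omega(r)$ by Lemma \ref{bubblelem}(1). Its closure meets $K\cap\overline B(x_\sigma,r)$, so it also lies in $O$.

Regard cells as singular chains in the usual way. Balls are convex, so there is a chain homotopy $H$ from this inclusion to $\varphi$, with $H(\sigma)$ in $B(x_\sigma,t_d)$ for $d=\dim\sigma<n$ and in $B(x_\sigma,\frac18)$ for $d=n$. All these balls lie in $Q$.

Now let $g\in\mathcal Z$. The chains $H(\partial g)$ and $\varphi(\partial g)$ lie in $\Nb_{22Dr}(Z)$, and hence in $Q'$. Therefore $\mu(g)=\mu(\varphi(g))$. The boundary of $\varphi(g)$ misses $\Omega(100Dr)$, so its local degree is constant on each component of that set. By \eqref{stable}, it is a constant $\kappa\in\mathbb Z$ on $A_i$. It is zero on the rest of $A$, which $\varphi(g)$ misses. Thus $\varphi(g)$ represents $\kappa\alpha_i$, and \eqref{divides} follows.
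\end{proof}

\subsection{An extremal scale and the proof of Theorem \ref{rotthm}}\label{rotsec}

Let $V=\R^N\setminus K$ and $d(p)=\dist(p,K)$. The representation defines a flat bundle $\mathcal E\to V$ of Euclidean planes. It has no global parallel section, since the stabilizer of a point of $\mathbb C$ is abelian. Differences of points in a fiber form a flat Hermitian line bundle $\vec{\mathcal E}$, whose holonomy around $\gamma$ is $e^{\pm i\theta\lk(\gamma,K)}$.

Let $U$ be a tubular neighborhood of $K$. The group $\pi_1(U\setminus K)$ is generated by a meridian, so the center of its rotation gives a parallel section $z$ of $\mathcal E$ over $U\setminus K$. For each $p\in V$, choose a nearest point $\hat p\in K$. Define $\xi(p)\in\mathcal E_p$ by transporting $z$ along the segment from $\hat p$ to $p$. Every interior point of this segment has $\hat p$ as its only nearest point, so $\xi$ is parallel along the segment.

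When the segment $[p,p']$ lies in $V$, let $c(p,p')\in\vec{\mathcal E}_p$ be the transport of $\xi(p')$ along it, minus $\xi(p)$. By flatness, the values of $c$ along a polygonal path in a convex subset of $V$, transported to the initial point, add up to the value of $c$ on the endpoints. Put $h=N+2$ and
\begin{equation}
\Phi=\sup\left\{\frac{|c(p,p')|}{d(p)^h}\;\middle|\;p\in V,\ |p-p'|\leq\tfrac12d(p)\right\}.
\end{equation}

\begin{lemma}\label{finite}
We have $0<\Phi<\infty$.
\end{lemma}

\begin{proof}
If $\Phi=0$, then $\xi$ is a global parallel section. For finiteness, note that $\xi=z$ near $K$, so the quotient vanishes when $d(p)$ is small. It remains to bound $c$. The complement of a large ball is simply connected, so $\mathcal E$ has a smooth section $\zeta$ which equals $z$ near $K$ and is parallel near infinity. Its covariant derivative has compact support in $V$. So the integral of $|\nabla\zeta|$ along any segment is at most some constant $I$. Then $|\xi-\zeta|\leq I$ everywhere, and $|c|\leq 3I$.
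\end{proof}

\begin{proof}[Proof of Theorem \ref{rotthm}]
Put $D=2\delta_0(K)$. Choose a pair $(p,p')$ which attains at least half of $\Phi$. Rescale $\R^N$ and the fibers so that $d(p)=1$ and $\Phi=1$. Then
\begin{equation}\label{extremal}
|c(p,p')|\geq\tfrac12,\qquad|c(y,y')|\leq d(y)^h\quad\text{whenever }|y-y'|\leq\tfrac12d(y).
\end{equation}
Let $x=\hat p$ and $x'=\widehat{p'}$. Then $|x-x'|\leq 3$, so a path in $K\cap B(x,4D)$ joins $x'$ to $x$.

Fix $\epsilon\in(0,\frac1{100})$, to be chosen later. Form a closed polygon with sides of length at most $\epsilon$, by subdividing $[x,p]$, $[p,p']$ and $[p',x']$ and returning to $x$ through a chain of points of $K\cap B(x,4D)$. By packing, we can do this with at most $C(D/\epsilon)^N$ vertices $y_i$.

Put $k=\lceil 4D/\epsilon\rceil$. The points $x+\frac jk(y_i-x)$, for $0\leq j\leq k$, are the images of the vertices of a cylinder divided into $F\leq C(D/\epsilon)^{N+1}$ squares. The cylinder has at most $2F$ vertices. Its edges map to segments of length at most $\epsilon$, its outer boundary maps to the polygon, and its inner boundary maps to $x$.

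Call a vertex \emph{thick} if its image satisfies $d\geq 3\epsilon$. Call an edge or a square thick if all its vertices are. Choose a spanning forest of the graph of thick vertices and edges which contains the edges along $[p,p']$. Trivialize $\vec{\mathcal E}$ at the thick vertices, unitarily, so that transport along the forest is the identity.

Any other thick edge closes up, through the forest, to a loop of length at most $2F\epsilon$ at distance at least $2\epsilon$ from $K$. Therefore transport along any thick edge is multiplication by a unit complex number $u$ with
\begin{equation}\label{gauge}
|u-1|\leq\omega:=\theta\cdot w(K,F).
\end{equation}

Orient the edges, following the polygon on the outer boundary. Define a cellular $1$-cochain $b$ with values in $\mathbb C$ by setting $b=c(y,y')$ on a thick edge from $y$ to $y'$, and $b=0$ on all other edges. By \eqref{extremal}, $|b|\leq(4D)^h$. We estimate $b$ on the boundary of each square.

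The vertices of a square that is not thick all satisfy $d<5\epsilon$. By \eqref{extremal}, its boundary contributes at most $4(5\epsilon)^h$.

The convex hull of a thick square lies in $V$. So the four values of $c$ around it, transported to one vertex, sum to zero. By \eqref{gauge}, omitting the transports changes this sum by at most $6\omega(4D)^h$. Replacing $c$ by $\pm b$ changes it by at most a further $4\omega(4D)^h$.

The sum over all squares is the sum of $b$ over the boundary of the cylinder. Edges with endpoints on $K$ are not thick, and $c$ vanishes along $(x,p]$ and $[p',x')$. The edges along $[p,p']$ lie in the forest, so they contribute exactly $c(p,p')$. Hence
\begin{equation}
\tfrac12\leq 4F(5\epsilon)^h+10F\omega(4D)^h.
\end{equation}
Since $h=N+2$, the first term on the right is at most $CD^{N+1}\epsilon$. Take $\epsilon$ to be a small constant multiple of $D^{-(N+1)}$, so that this term is at most $\frac14$. Then $F(4D)^h\leq CD^{(N+2)^2}=CD^\nu$, and so $\omega\geq 1/(CD^\nu)$. As $w(K,L)$ is nondecreasing in $L$, the theorem follows.
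\end{proof}

\subsection{Spun torus knots and the proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Spinning preserves the knot group and its meridians \cite{artin,friedman}. So, writing $q=2k+1$, the group of $K$ is
\[
\langle u,v\mid(uv)^ku=v(uv)^k\rangle,
\]
with $u$ and $v$ meridians. Let $t=e^{i\pi/q}$. Send $u$ and $v$ to the rotations through $\pi/q$ about $0$ and $1$. Then $uv$ is a rotation about $t/(1+t)$ with linear part $t^2$, and
\[
(uv)^k(0)=\frac{t(1-t^{2k})}{1+t}=\frac{t-t^q}{1+t}=1.
\]
Thus $(uv)^k$ conjugates $u$ to $v$, and we have a nonabelian representation with $\theta=\pi/q$.

Put $D=2\delta_{n-2}(K)\geq 2\delta_0(K)$, which we may assume finite. Theorems \ref{rotthm} and \ref{windthm} give
\[
q\leq CD^\nu\,w(K,CD^\nu)\leq\exp\exp(D^C),
\]
which is the asserted bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Linear local contractibility with constant $D$ means that $K\cap B(x,r)$ contracts in $K\cap B(x,Dr)$ whenever $Dr\leq\operatorname{diam}K$. For larger $r$, the target of \eqref{def} is the homology of a sphere. So $\delta_{n-1}(K)\leq D$.

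An embedding $f$ of the round sphere is weakly $D$-quasisymmetric \cite{tv} if $|z-x|\leq|y-x|$ implies $|f(z)-f(x)|\leq D|f(y)-f(x)|$. Given a cycle in $K\cap B(f(x),r)$, take the smallest closed cap about $x$ which contains its preimage. The image of this cap lies in $B(f(x),Dr)$ and has no reduced homology below degree $n$. So again $\delta_{n-1}(K)\leq D$.

Finally, $\delta_{n-2}=\delta_0\leq\delta$ when $n=2$. In each case Theorem \ref{main} bounds $q$.
\end{proof}

\end{document}
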